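\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}

\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Supersingular loci and Newton strata]{Supersingular loci and Newton strata in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X\to S$ be any smooth projective family over a number field. We show that, modulo all large primes, its supersingular fibers move only within the closure of those subvarieties of $S$ whose period domain is Hermitian symmetric, and we bound the dimension in which they move. When the monodromy is simple, we determine the codimension of every Newton stratum that moves in moduli, on an open set independent of the prime. There is no restriction on the weight.
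\end{abstract}
\maketitle

\section{Introduction}

Igusa\cite{Ig} proved that the Hasse invariant of the Legendre family has simple zeros. His argument has two steps: the invariant satisfies the Picard--Fuchs equation mod~$p$, and a solution of that equation cannot vanish too much. Adolphson and Sperber\cite{AS} carried out the first step for arbitrary families of toric exponential sums, whose Hasse invariants they built from mod $p$ solutions of $A$-hypergeometric systems. A Hasse invariant, however, records only a leading $p$-adic term. Our aim is to carry out both steps for the whole Newton polygon, and so to let the differential equation determine the size of the Newton strata.

Let $K\subseteq\C$ be a number field and ${\mathfrak o}={\mathcal O}_K[1/N]$. Let $S$ be a smooth quasi-projective ${\mathfrak o}$-scheme with $S_\C$ connected, let $X\to S$ be smooth and projective, and put ${\mathcal H}=H^w_{\rm dR}(X/S)$ for some fixed $w$. We enlarge $N$ so that ${\mathfrak o}$ is unramified over $\Z$, all Hodge cohomology sheaves are locally free, and the Hodge spectral sequence degenerates. The letter $k$ denotes the algebraic closure of a residue field of ${\mathfrak o}$, and $p$ denotes its characteristic. Crystalline cohomology in degree $w$ gives an $F$-isocrystal ${\mathcal E}$ on $S_k$. A fiber is {\it supersingular\/} if all its slopes equal $w/2$.

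Subvarieties are irreducible and locally closed. Call a subvariety $Z\subseteq S_k$ {\it split\/} if, on a dense open subset of $Z$, ${\mathcal E}$ is a direct sum of $F$-isocrystals each having a single slope. Every component of the supersingular locus is split. So is every subvariety on which ${\mathcal E}$ is constant.

For a subvariety $Y\subseteq S_\C$, let $\g_Y$ be the Lie algebra of the Zariski closure of the monodromy group of ${\mathcal H}$ on the smooth locus of $Y$. It is semisimple and carries a variation of Hodge structure of weight $0$ (\cite{De}, \cite{An}). Call $Y$ {\it Hermitian\/} if the only Hodge types in $\g_Y$ are $(-1,1)$, $(0,0)$ and $(1,-1)$. The period domain of $Y$ is then a Hermitian symmetric domain, of dimension $\delta(Y)=\dim\g_Y^{-1,1}$, so that a finite cover of $Y$ maps to a connected Shimura variety.

The purity theorem of de Jong and Oort\cite{dJO} bounds the dimension of a Newton stratum from below. Matching upper bounds were proved for Siegel varieties by Oort\cite{Oo} and for Shimura varieties of PEL type by Hamacher\cite{Ha}. In these cases the codimension is the length function $c$ of Chai\cite{Ch}. The proofs depend on the deformation theory of $p$-divisible groups, which is not available in higher weight. For hypersurfaces one has the generic ordinarity theorem of Illusie\cite{Il}, and for Calabi--Yau varieties the work of van der Geer and Katsura\cite{GK} on the first slope.

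The work closest to ours is that of Urbanik and Yang. Urbanik\cite{Ur} used jets of period maps mod $p$ to constrain ordinary subvarieties carrying extra algebraic cycles. Urbanik and Yang\cite{UY}, in their study of the moduli of curves, applied the complex Ax--Schanuel theorem to supersingular loci. The principle that this theorem can control a condition peculiar to characteristic $p$ appears there. The observation that Griffiths transversality forces intersections to be atypical is due to Baldi, Klingler, and Ullmo\cite{BKU}.

Our first result is that families of the kind discovered by Moret-Bailly\cite{MB} come only from Shimura varieties. We show that, for all large $p$, every split subvariety of $S_k$ of dimension $e\geq1$ lies in the Zariski closure of the Hermitian subvarieties $Y\subseteq S_\C$ satisfying
\begin{equation}\label{bound}
e\leq\dim Y-\tfrac12\delta(Y)
\end{equation}
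(Theorem~\ref{main}). No hypothesis is made on the family. Our second result concerns all Newton polygons. Suppose that the monodromy Lie algebra of $S_\C$ is simple over~$\Q$, and let $r$ be the rank of the period map. We find a dense open set $U\subseteq S$, independent of $p$, such that every component $Z$ of a Newton stratum in $U_k$ satisfies
\[ \codim Z=c(Z)\qquad\text{or}\qquad\codim Z\geq r \]
(Theorem~\ref{strata}). For hypersurfaces of odd dimension, $c(Z)$ counts lattice points between the Hodge and Newton polygons, and the second alternative means that $Z$ is a point in moduli. The method does not decide which strata are nonempty, says nothing about isolated points, and does not make the excluded primes explicit.

In Sections 2 and 3 we attach to any subvariety of $S_k$ a flag that is horizontal mod $p$, and we show that the Newton polygon forces the Hodge filtration into special position with respect to it. This flag plays the part of the mod $p$ solutions of \cite{AS}. In Section 4 we determine which special positions a complex period map can maintain. Section 5 joins the two by letting $p$ tend to infinity. The theorems follow in Sections 6 and~7.

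\section{Horizontal flags}

Let $L$ be a complete discretely valued field with uniformizer $p$ and let $V$ be a finite-dimensional $L$-vector space. A {\it valuation\/} on $V$ is a map $v:V\to{\mathbb R}\cup\{\infty\}$, infinite only at $0$, with $v(ax)={\rm ord}_p\,a+v(x)$ and $v(x+y)\geq\min\{v(x),v(y)\}$. A basis $\{e_i\}$ is {\it orthogonal\/} for $v$ if $v(\sum a_ie_i)=\min v(a_ie_i)$ always. Any two valuations have a common orthogonal basis (\cite[Section~1]{BrT}). Using orthogonal bases, a valuation on $V$ induces one on $\End V$ and on any scalar extension of $V$.

The {\it midpoint\/} $v*v'$ is the valuation for which a common orthogonal basis $\{e_i\}$ of $v$ and $v'$ is orthogonal, with values $(v(e_i)+v'(e_i))/2$. It is the least valuation that is everywhere $\geq(v+v')/2$. Hence it is independent of the basis and monotone in each argument. Midpoints commute with direct sums, with scalar extension, and with passage to $\End V$.

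Let $\sigma$ be an isometric endomorphism of $L$ and let $\Phi:V\to V$ be $\sigma$-linear with bijective linearization. Define $\Phi v$ by declaring $\{\Phi e_i\}$ orthogonal with values $v(e_i)$. Thus $(\Phi v)(\Phi x)=v(x)$. Put
\[ m_j(v)=v*\Phi^{2^j}v,\qquad v^{(n)}=m_0m_1\cdots m_{n-1}(v). \]
If $\Psi$ is a power of $\Phi$ and $v\geq\Psi^2v+2a$, then
\[ v*\Psi v\geq(\Psi^2v*\Psi v)+a=\Psi(v*\Psi v)+a. \]
Applying this $n$ times gives
\begin{equation}\label{half}
v\geq\Phi^{2^n}v+2^na\quad\text{implies}\quad v^{(n)}\geq\Phi v^{(n)}+a.
\end{equation}
(This way of reducing displacement is familiar in nonpositive curvature, see \cite{BGS}. The displacement of Frobenius on a building was studied by Rapoport and Zink\cite{RZ}.)

A lattice $M\subseteq V$ defines the valuation $v_M(x)=\max\{j\mid x\in p^jM\}$. The {\it flag of\/} a valuation $\xi$ is the decreasing filtration of $M/pM$ whose step of index $t\in{\mathbb R}$ is the image of $\{x\in M\mid\xi(x)\geq t\}$. If $\{e_i\}$ is a basis of $M$ orthogonal for $\xi$, this step is spanned by the $e_i$ with $\xi(e_i)\geq t$. The {\it last step\/} is the smallest nonzero one. We write $F^\bullet$ for the flag of $x\mapsto v_M(\Phi x)$ when $\sigma$ is bijective.

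Now let $\kappa$ be an algebraically closed field of characteristic $p$, let $W=W(\kappa)$ and $L=W[1/p]$, and let $\sigma$ be the Frobenius. Let $V=\bigoplus V_\lambda$ be the slope decomposition. A valuation $v$ is {\it graded\/} if it is the direct sum of its restrictions to the $V_\lambda$. In that case $v[s]$ denotes the graded valuation equal to $v+s\lambda$ on $V_\lambda$.

\begin{lemma}\label{last}
Let $\lambda_-$ and $\lambda_+$ be the least and greatest slopes of $V$.

{\rm (a)} For large $n$, the last step of the flag of $v^{(n)}$ lies in $F^{\lceil\lambda_-\rceil}$.

{\rm (b)} Suppose $v$ is graded. For large $n$, and for $s$ large in terms of $n$, the last step of the flag of $v^{(n)}[s]$ lies in $F^{\lceil\lambda_+\rceil}$.
\end{lemma}

\begin{proof}
(a) By the Dieudonn\'e--Manin theorem there is a constant $C$ such that $v\geq\Phi^mv+m\lambda_--C$ for all $m\geq0$. By \eqref{half}, for large $n$ the valuation $\xi=v^{(n)}$ satisfies
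\begin{equation}\label{expand}
\xi(\Phi x)>\xi(x)+\lceil\lambda_-\rceil-1\quad\text{for all $x\neq0$.}
\end{equation}
Let $t$ be the maximum of $\xi-v_M$. A nonzero element of the last step lifts to some $x\in M$ with $\xi(x)=t$. Then
\[ v_M(\Phi x)\geq\xi(\Phi x)-t>\lceil\lambda_-\rceil-1, \]
and the left-hand side is an integer.

(b) Put $\xi=v^{(n)}[s]$ and choose $t$ and $x=\sum x_\lambda$ as before. We have $t\geq s\lambda_+-C'$ with $C'$ independent of $s$, so $v^{(n)}(x_\lambda)\geq s(\lambda_+-\lambda)-C'$. For large $s$ this gives $x_\lambda\in pM$ whenever $\lambda<\lambda_+$. We may therefore replace $x$ by $x_{\lambda_+}$. On $V_{\lambda_+}$ the inequality \eqref{expand} holds with $\lambda_+$ in place of $\lambda_-$, and we conclude as in~(a).
\end{proof}

Let $Z\subseteq S_k$ be a subvariety with function field $E$, and let $\kappa$ be an algebraic closure of $E$. Take $M=H^w_{\rm cris}(X_\kappa/W)$, so that $M/pM={\mathcal H}\otimes\kappa$. By Mazur's theorem (\cite[Theorem~8.26]{BO}), $F^\bullet$ is the Hodge filtration. Let ${\rm pr}_\lambda$ be the slope projectors and let
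\[ M'=\bigoplus_\lambda{\rm pr}_\lambda(M\cap V_{\leq\lambda}) \]
be the associated graded lattice. We shall use the valuations
\begin{equation}\label{xi}
\xi_n=v_M^{(n)},\qquad\xi_{n,s}=v_{M'}^{(n)}[s].
\end{equation}

\begin{proposition}\label{horiz}
The flag of $\xi_n$ comes from a flag of ${\mathcal H}\otimes E$ that is stable under the Gauss--Manin connection. If $Z$ is split, the same holds for the flag of $\xi_{n,s}$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be a Cohen ring of $E$ and let $t_1,\dots,t_e\in\Lambda$ lift a separating transcendence basis of $E/k$. The derivations $\partial/\partial t_j$ act on $\Lambda$, and so does a Frobenius lift with $\sigma(t_j)=t_j^p$. The value of the crystal on $\Lambda$ is a free module $M_0$ lifting ${\mathcal H}\otimes E$, with operators $\Phi$ and $\nabla_j$ satisfying
\[ \nabla_j\Phi=pt_j^{p-1}\Phi\nabla_j. \]
There is a Frobenius-equivariant embedding $\Lambda\to W$ lifting $E\subseteq\kappa$, and $M=M_0\otimes_\Lambda W$.

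Call a valuation $v$ on $M_0[1/p]$ horizontal if $v(\nabla_jx)\geq v(x)$ for all $x$ and $j$. The flag of a horizontal valuation is stable under the connection. By the Leibniz rule, horizontality can be checked on an orthogonal basis. It follows that $v_{M_0}$ is horizontal, and the displayed relation shows that $\Phi v$ is horizontal when $v$ is. If $v$ and $v'$ are horizontal and $\{e_i\}$ is orthogonal for both, then
\[ (v*v')(\nabla_je_i)\geq\tfrac12\big(v(\nabla_je_i)+v'(\nabla_je_i)\big)\geq(v*v')(e_i), \]
so $v*v'$ is horizontal. Thus $v_{M_0}^{(n)}$ is horizontal, and its scalar extension is $\xi_n$.

If $Z$ is split, the ${\rm pr}_\lambda$ are defined on $M_0[1/p]$ and commute with the $\nabla_j$. Then $M'$ comes from a lattice stable under the $\nabla_j$, and the operation $v\mapsto v[s]$ preserves horizontality. The same argument applies.
\end{proof}

\section{Frobenius and monodromy}

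In this section we express Lemma~\ref{last} in terms of the root system of a monodromy group. Let $Y\subseteq S_\C$ be a smooth subvariety, let $x\in Y$, and put $H={\mathcal H}_x$ and $\g=\g_Y\subseteq\End H$. The trace form gives a decomposition of Hodge structures $\End H=\g\oplus\g^\perp$.

Let $G\supseteq B\supseteq T$ be the pinned split adjoint group over $\Z$ with complex Lie algebra $\g$, and let $\rho$ be half the sum of the positive roots. A real cocharacter $y$ of $T$ defines a filtration on each representation of $G$: the step of index $t$ is the sum of the weight spaces with $\pair{\chi}{y}\geq t$. We identify $\g$ with ${\rm Lie}\,G_\C$ so that its Hodge filtration is defined by an {\it antidominant\/} cocharacter $\mu$. (Antidominance corresponds to listing slopes in increasing order.) Note that
\begin{equation}\label{rho}
-\pair{\rho}{\mu}=\frac12\sum_{\pair{\alpha}{\mu}>0}\pair{\alpha}{\mu},
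\end{equation}
the sum being over roots. This equals $\delta(Y)/2$ when $Y$ is Hermitian.

\begin{lemma}\label{spread}
There is a ring ${\mathfrak o}\subseteq R\subseteq\C$, smooth and of finite type over $\Z$, over which $x$, the filtered decomposition $\g\oplus\g^\perp$, and the filtered identification $\g={\rm Lie}\,G$ are defined, with the following property. For every algebraically closed field $\kappa$ of positive characteristic and every homomorphism $R\to W=W(\kappa)$, conjugation by the crystalline Frobenius of $H_R\otimes W$ preserves $\g_L$ and $\g^\perp_L$, where $L=W[1/p]$.
\end{lemma}

\begin{proof}
Let $J_m\subseteq H^{\otimes m}$ be the space of monodromy invariants. The algebraic monodromy group is reductive and preserves a nondegenerate form, so it is the pointwise stabilizer of finitely many of the $J_m$. Hence $\g$ is the annihilator of these~$J_m$. Let $\overline X_m$ be a smooth projective compactification of the $m$-th fiber power of $X_Y$ over $Y$. By the theorem of the fixed part (\cite[4.1.1]{De}), $J_m$ is the image of
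\[ H^{mw}_{\rm dR}(\overline X_m)\to H^{mw}_{\rm dR}(X_x^m)\to H^{\otimes m}, \]
the second map being the K\"unneth projection. Choose $R$ so that the $\overline X_m$ have smooth projective models over $R$ containing $X_x^m$, and so that these images and their annihilator commute with base change. After base change to $W$ both maps commute with Frobenius. Thus Frobenius preserves each $J_m\otimes L$, hence also $\g_L$ and its orthogonal complement.
\end{proof}

Fix such a homomorphism $R\to W$. On $\g_L$ we have $\Phi=b\tau\sigma$, with $b\in G(L)$ and $\tau$ a pinned automorphism. The slope grading of $\g_L$ is given by a rational cocharacter $\nu_b$ of $G_L$. Its antidominant conjugate $\nu$, the {\it Newton point}, is fixed by $\tau$ (\cite{Ko}). For each orbit $I$ of $\tau$ on the simple roots, let $\omega_I$ be the sum of the corresponding fundamental weights. Then $\rho=\sum_I\omega_I$. The length function of Chai (\cite{Ch}, \cite{Ha}) is
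\begin{equation}\label{c}
c=\sum_I\big\lceil\pair{\omega_I}{\nu-\mu}\big\rceil.
\end{equation}

Let $Q\supseteq B$ be a parabolic subgroup, and let $\mu'$ be a Weyl conjugate of $\mu$ such that $\pair{\alpha}{\mu'}\leq0$ for the positive roots $\alpha$ of the Levi subgroup of $Q$. Consider a flag in $H_R\otimes\kappa$ or in $H$, and let ${\mathfrak Q}$ be the algebra of endomorphisms preserving it. We say that the flag has {\it position\/} $(Q,\mu')$ if
\begin{equation}\label{dec}
{\mathfrak Q}=({\mathfrak Q}\cap\g)\oplus({\mathfrak Q}\cap\g^\perp)
\end{equation}
and some element of $G$ carries ${\mathfrak Q}\cap\g$ to ${\rm Lie}\,Q$ and the Hodge filtration of $\g$ to the filtration defined by $\mu'$. Define $\xi_n$ and $\xi_{n,s}$ by \eqref{xi}, with $M=H_R\otimes W$.

\begin{proposition}\label{position}
For suitable $n$, the flag of $\xi_n$ has a position $(Q,\mu')$ with
\begin{equation}\label{ineq1}
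\pair{\omega_I}{\mu'}\geq\pair{\omega_I}{\nu}\quad\text{for all $I$.}
\end{equation}
For suitable $n$ and $s$, the flag of $\xi_{n,s}$ has a position $(Q,\mu')$ with
\begin{equation}\label{ineq2}
\pair{\omega_I}{\mu'}\geq0\quad\text{for all $I$.}
\end{equation}
\end{proposition}

\begin{proof}
We recall some standard properties of the Bruhat--Tits building ${\mathcal B}$ of $G_L$ (see \cite{Co}). Let $V$ be a representation of $G$ on a free $W$-module. A point $y$ of the apartment $X_*(T)\otimes{\mathbb R}$ defines the valuation on $V_L$ for which a basis of weight vectors is orthogonal, a basis vector of weight $\chi$ having value $\pair{\chi}{y}$. This extends to a $G(L)$-equivariant map from ${\mathcal B}$ to valuations on $V_L$. The map preserves midpoints, because any two points lie in a translate of the apartment. The origin $o$ gives the valuation of the lattice $V$. The transformation $\Phi=b\tau\sigma$ acts on ${\mathcal B}$, compatibly with its action on $V_L$ whenever $V$ is defined over $\Z$ and carries an action of $\tau$. Finally, every point of ${\mathcal B}$ is $gy$ with $g\in G(W)$ and $y$ in the apartment. Its flag on each $V\otimes\kappa$ is the translate by $g$ of the filtration defined by $y$.

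The valuation induced by $v_M$ on $\End H_L$ is the direct sum of the valuation of $o$ on $\g_L$ and a valuation on $\g_L^\perp$. By Lemma~\ref{spread}, the valuation induced by $\xi_n$ is likewise a direct sum, and its first summand comes from the point $o^{(n)}\in{\mathcal B}$ obtained by the same sequence of midpoints. Since ${\mathfrak Q}$ is the step of index $0$ of the induced flag, \eqref{dec} holds. The Hodge filtration of $\g_\kappa$ is the flag of $\Phi^{-1}o$.

The parabolic subgroups of $G_\kappa$ attached to $o^{(n)}$ and $\Phi^{-1}o$ share a maximal torus. After conjugation, the two flags are therefore defined, in all representations at once, by a dominant real cocharacter $y$ of $T$ and a Weyl conjugate $\mu'$ of $\mu$. Let $Q$ be the parabolic subgroup of $y$. Using the Weyl group of its Levi subgroup, we arrange that $\pair{\alpha}{\mu'}\leq0$ for the positive roots of that subgroup. The flag of $\xi_n$ then has position $(Q,\mu')$.

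Let $\chi$ be a positive multiple of $\omega_I$ in the root lattice, and let $V$ be the Weyl module of highest weight $\chi$. Then $\tau$ acts on $V$, and the least slope of $\Phi$ on $V_L$ is $\pair{\chi}{\nu}$. Since $y$ is dominant, the highest weight vector of $V\otimes\kappa$ lies in the last step of the filtration defined by $y$. It lies in $F^j$ exactly when $j\leq\pair{\chi}{\mu'}$. Lemma~\ref{last}(a) now gives \eqref{ineq1}, once $n$ is large enough for each $I$.

For the second assertion, let ${\mathcal B}'$ be the union of the apartments of the maximal split tori centralizing $\nu_b$. This is the extended building of the centralizer of $\nu_b$. It is stable under $\Phi$, under midpoints, and under translation by $s\nu_b$. Its points define graded valuations, on which this translation is the operation $[s]$. By the Iwasawa decomposition, $o=uo'$ with $o'\in{\mathcal B}'$ and $u$ in the unipotent radical of the stabilizer of the filtration $(\g_L)_{\leq\lambda}$. So $o'$ defines the associated graded lattice of $\g_W$. Passing to associated graded lattices commutes with $\End$ and with the decomposition $\g\oplus\g^\perp$. Hence $\xi_{n,s}$ induces on $\End H_L$ a direct sum whose first summand comes from $o'^{(n)}+s\nu_b\in{\mathcal B}'$. We now argue as before with Lemma~\ref{last}(b), noting that the greatest slope on $V_L$ is nonnegative.
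\end{proof}

{\bf Example 1:} Let $w$ be odd, let $\dim H=2g$, and suppose $\g={\mathfrak{sp}}(H)$. Then $\tau=1$, and $\mu$ and $\nu$ list the Hodge and Newton slopes of $H$, diminished by $w/2$. If ${\rm HP}$ and ${\rm NP}$ are the two polygons, then
\begin{equation}\label{csp}
c=\sum_{j=1}^g\big\lceil{\rm NP}(j)-{\rm HP}(j)\big\rceil.
\end{equation}
This is the number of lattice points $(j,y)$ with $1\leq j\leq g$ and ${\rm HP}(j)\leq y<{\rm NP}(j)$. The cocharacter $\mu'$ is a rearrangement $m_1,\dots,m_{2g}$ of the Hodge slopes. By the symmetry of the polygons, \eqref{ineq1} says that $m_1+\dots+m_j\geq{\rm NP}(j)$ for all $j\leq2g$.

\section{Period maps and Schubert cells}

Let $Y\subseteq S_\C$ be a smooth subvariety. In this section $\g$ denotes either $\g_Y$ or an ideal of $\g_Y$ defined over $\Q$, and $G$ is its complex adjoint group. Our conclusions are local, so we may pass to a finite \'etale cover of $Y$. Then $\g$ is a variation of Hodge structure whose monodromy is a Zariski dense subgroup of $G$. Let $\check D$ be the flag variety of $G$-conjugates of the Hodge filtration of $\g$. Parallel transport to a point $x$ defines the period map $\Pi$ from a neighborhood of $x$ to $\check D$. By Griffiths transversality, $d\Pi$ takes values in $F^{-1}\g/F^0\g$.

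Call $x\in Y$ {\it general\/} if it is Hodge generic and the period map of each rational ideal of $\g_Y$ has maximal rank at $x$. This excludes only countably many proper analytic subsets. If a subvariety $Y'\subseteq Y$ contains a general point, then $\g_{Y'}$ is a rational ideal of $\g_Y$ (\cite[Theorem~1]{An}). By the theorem of the fixed part, the period map of the complementary ideal is constant on $Y'$.

Let $P\to Y$ be the principal $G$-bundle of Lie algebra isomorphisms $\g_y\to\g_x$ in the component of the identity. It has a regular flat connection with Galois group $G$. We use the Ax--Schanuel theorem in the following form, due to Bl\'azquez-Sanz, Casale, Freitag, and Nagloo\cite[Theorem~A]{BCFN} (for period maps it is due to Bakker and Tsimerman\cite{BT}). Let ${\mathcal V}$ be an irreducible analytic germ in a horizontal leaf of $P$. Suppose that the Zariski closure of its projection to $Y$ has {\it full monodromy}, meaning that the monodromy there is still Zariski dense in $G$. Then the Zariski closure $\overline{\mathcal V}$ in $P$ satisfies
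\begin{equation}\label{AxS}
\dim\overline{\mathcal V}\geq\dim{\mathcal V}+\dim G.
\end{equation}

Let $(Q,\mu')$ be as in Section 3, and choose the pinning of $G$ so that $\Pi(x)$ is the filtration defined by $\mu'$. Let $\Omega\subseteq\check D$ be the $Q$-orbit of $\Pi(x)$. Its normal space $\g/({\rm Lie}\,Q+F^0)$ has weights $-\alpha$, where $\alpha$ runs over the positive roots with $\pair{\alpha}{\mu'}>0$.

\begin{proposition}\label{transverse}
Let ${\mathcal V}$ be an irreducible component of the germ of $\Pi^{-1}(\Omega)$ at~$x$, and suppose that its Zariski closure has full monodromy. Then $\Pi$ is transverse to $\Omega$ at some point of ${\mathcal V}$. Moreover,
\begin{equation}\label{one}
\pair{\alpha}{\mu'}\leq1\quad\text{for all roots $\alpha>0$,}
\end{equation}
and $\dim Y-\dim{\mathcal V}=\codim\Omega=\pair{\rho}{\mu'-\mu}$.
\end{proposition}

\begin{proof}
Put $\ell=\codim\Omega$. Transporting the Hodge filtration gives an algebraic $G$-equivariant map $P\to\check D$. The preimage $P_\Omega$ of $\Omega$ is smooth over $Y$ and has pure codimension $\ell$ in $P$. Lift ${\mathcal V}$ to the leaf through the identity. Since $\dim{\mathcal V}\geq\dim Y-\ell$, inequality \eqref{AxS} gives
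\[ \dim P_\Omega\geq\dim\overline{\mathcal V}\geq\dim{\mathcal V}+\dim G\geq\dim P_\Omega. \]
So $\dim{\mathcal V}=\dim Y-\ell$ and $\overline{\mathcal V}$ is the closure of a component of $P_\Omega$.

Consider the horizontal tangent vectors of $P_\Omega$. At a point over $y\in Y$ they form the kernel of the map from $T_yY$ to the normal space of $\Omega$. Let $P_\Omega^\circ$ be the dense Zariski open set on which the dimension of this kernel is locally constant. There these vectors form an integrable distribution, because the connection is flat. By density, ${\mathcal V}$ has a point in $P_\Omega^\circ$ that lies on no other component of $\Pi^{-1}(\Omega)$. The integral manifold through this point is locally contained in ${\mathcal V}$. The kernel therefore has dimension at most $\dim Y-\ell$, which is the asserted transversality.

By Griffiths transversality, ${\rm Lie}\,Q+F^{-1}=\g$ at one point of $\Omega$, and hence at all of them. This is \eqref{one}. Finally, \eqref{rho} gives
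\[ \pair{\rho}{\mu'-\mu}=\frac12\sum_{\alpha>0}\big(\pair{\alpha}{\mu'}+|\pair{\alpha}{\mu'}|\big), \]
and by \eqref{one} the right-hand side is $\ell$.
\end{proof}

We deduce that a period map which is not Hermitian has small rank. Bounds of this kind, in level at least three, were obtained by Khelifa\cite{Kh}.

\begin{proposition}\label{rank}
Suppose $\g$ is simple over $\Q$ and $\pair{\alpha}{\mu}\geq2$ for some root $\alpha$. Then the generic rank $r$ of $\Pi$ satisfies $r<-\pair{\rho}{\mu}$.
\end{proposition}

\begin{proof}
Put $y_1=-\mu+\frac12\pair{\alpha}{\mu}\alpha^\vee$, so that $\pair{\alpha}{y_1}=0$. Choose $y$ very near $y_1$, orthogonal to $\pm\alpha$ and to no other root. Define a new positive system, consisting of $\alpha$ and the roots $\beta$ with $\pair{\beta}{y}>0$. Let $a$ be the number of its roots $\beta$ with $\pair{\beta}{\mu}=1$. Each such $\beta$ has $\pair{\beta}{y_1}\geq0$, hence $\pair{\beta}{\alpha^\vee}>0$. So $\alpha-\beta$ is a root. It is negative in the new system and $\pair{\alpha-\beta}{\mu}\geq1$. Counting $\alpha$, the $\beta$, and the $\alpha-\beta$ in \eqref{rho}, we get $-\pair{\rho}{\mu}\geq a+1$. It remains to show that $r\leq a$.

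Let $\Omega$ be the orbit of the filtration defined by $\mu$ under the Borel subgroup of the new system. At every point of $P_\Omega$, the map from the tangent space of $Y$ to the normal space of $\Omega$ has rank at most $a$, by Griffiths transversality. Choose a point of $P_\Omega^\circ$ over a general point of $Y$, and take it as base point. The integral manifold through it lies in a component ${\mathcal V}$ of $\Pi^{-1}(\Omega)$ of codimension at most $a$. If $a<r$, then $\Pi$ is not constant on ${\mathcal V}$. The monodromy of the Zariski closure of ${\mathcal V}$ then gives a nonzero rational ideal of $\g$, so it is full. But $\alpha$ violates \eqref{one} for the new system, contradicting Proposition~\ref{transverse}.
\end{proof}

\section{Passage to characteristic zero}

Suppose given subvarieties $Z_i\subseteq S_{k_i}$, $i=1,2,\dots$, all of dimension $e\geq1$, with ${\rm char}\,k_i\to\infty$. Their degrees may be unbounded. Let $E_i$ be the function field of $Z_i$, let $\kappa_i$ be its algebraic closure, and let $x_i\in S(E_i)$ be the generic point. Fix a nonprincipal ultrafilter; ``almost all $i$'' will refer to it. The ultraproducts $E\subseteq\kappa$ of the $E_i\subseteq\kappa_i$ are extensions of $K$, and the $x_i$ define a point $x\in S(E)$. The field $\kappa$ is algebraically closed and has the cardinality of the continuum, so it is $K$-isomorphic to $\C$. Fix an isomorphism. In the applications we shall choose it with care.

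Almost all $x_i$ lie in one affine open subset of $S$. Among a finite set of generators of its coordinate ring there are $t_1,\dots,t_e$ that give a separating transcendence basis of $E_i/k_i$ for almost all $i$. The derivations $\partial/\partial t_j$ induce commuting derivations $\partial_j$ of $E$. Since $E$ has characteristic zero, we have the Taylor homomorphism
\[ \theta:E\to\C[[s_1,\dots,s_e]],\qquad\theta(a)=\sum_{J\in{\mathbb N}^e}\partial^J(a)\,\frac{s^J}{J!}. \]
Then $\hat x=\theta(x)$ is a formal germ in $S_\C$ centered at $x$. It is an immersion, because $\theta(t_j)=t_j+s_j$.

Let $Y\subseteq S_\C$ be a smooth subvariety through which $\hat x$ factors, let $\g=\g_Y$, and let $R$ be as in Lemma~\ref{spread}. For almost all $i$, the inclusion $R\subseteq\kappa$ is represented by homomorphisms $R\to\kappa_i$ sending $x$ to $x_i$. These lift to $W(\kappa_i)$ because $R$ is smooth. Thus $\tau$, the $\omega_I$, and $\nu$ are defined for almost all $i$.

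\begin{proposition}\label{limit}
Suppose that the Zariski closure of $\hat x$ in $Y$ has full monodromy. Then there is a Weyl conjugate $\mu'$ of $\mu$, satisfying \eqref{one}, such that

{\rm (a)} $\dim Y-e\geq\pair{\rho}{\mu'-\mu}$;

{\rm (b)} for each rational ideal $\h\subseteq\g$, the period map of $\h$ has generic rank at least $\pair{\rho_\h}{\mu'-\mu}$, where $\rho_\h$ is half the sum of the positive roots of $\h$;

{\rm (c)} the inequalities \eqref{ineq1} hold for almost all $i$.

If all $Z_i$ are split, one may require \eqref{ineq2} in place of \eqref{ineq1}.
\end{proposition}

\begin{proof}
Propositions~\ref{horiz} and~\ref{position} give, for almost all $i$, a horizontal flag in ${\mathcal H}\otimes E_i$ with a position satisfying \eqref{ineq1}, or \eqref{ineq2} in the split case. There are finitely many positions, so one position $(Q,\mu')$ occurs for almost all $i$. The ultraproduct of the flags is a flag ${\mathcal F}$ in ${\mathcal H}\otimes E$, stable under the operators $\nabla(\partial_j)$. By \L o\'s's theorem, ${\mathcal F}\otimes\C$ has position $(Q,\mu')$. After conjugating the pinning we have ${\mathfrak Q}\cap\g={\rm Lie}\,Q$, and $\Pi(x)$ is defined by $\mu'$. Let $\Omega$ be the $Q$-orbit of $\Pi(x)$.

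We claim that $\Pi\circ\hat x$ factors through $\Omega$. The map $\theta$ intertwines $\partial_j$ with $\partial/\partial s_j$. So $\theta^*{\mathcal F}$ is a horizontal flag in $\hat x^*{\mathcal H}$, and it is constant in the flat trivialization. Some basis of ${\mathcal H}\otimes E$ splits both ${\mathcal F}$ and the Hodge filtration, and its image under $\theta$ does the same along $\hat x$. Hence $\dim({\mathfrak Q}\cap F^0\End{\mathcal H})$ takes the same value at the closed and generic points of ${\rm Spec}\,\C[[s]]$. By \eqref{dec} this number is
\[ \dim({\rm Lie}\,Q\cap F^0\g)+\dim({\mathfrak Q}\cap F^0\g^\perp). \]
Both terms are upper semicontinuous, so each takes the same value at the two points. The images of the two points in $\check D$ thus lie in $Q$-orbits of the same dimension. One orbit is in the closure of the other, so they are equal. This proves the claim.

As $\C[[s]]$ is a domain, $\hat x$ factors through an irreducible component ${\mathcal V}$ of the germ $\Pi^{-1}(\Omega)$. As $\hat x$ is an immersion, $\dim{\mathcal V}\geq e$. Proposition~\ref{transverse} applies to ${\mathcal V}$ and gives \eqref{one} and~(a). For (b), note that $\check D$ and $\Omega$ are products of the corresponding objects for $\h$ and its complementary ideal. At a point of transversality, the differential of the period map of $\h$ surjects onto the $\h$-part of the normal space of $\Omega$. That part has dimension $\pair{\rho_\h}{\mu'-\mu}$.
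\end{proof}

\section{Supersingular loci}

For $e\geq1$, let $\Sigma_e$ be the Zariski closure, in the ${\mathfrak o}$-scheme $S$, of the union of the images of all Hermitian subvarieties $Y\subseteq S_\C$ satisfying \eqref{bound}. These closed sets are determined by the complex variation of Hodge structure. We can now prove our main result.

\begin{theorem}\label{main}
There is a constant $p_0$, depending only on $X\to S$, such that for $p>p_0$ every split subvariety of $S_k$ of dimension $e\geq1$ is contained in $\Sigma_e$. In particular, every component of dimension $e\geq 1$ of the supersingular locus is contained in $\Sigma_e$, and the supersingular locus has dimension at most
\[ \max\big\{\dim Y-\tfrac12\delta(Y)\ \big|\ \text{$Y\subseteq S_\C$ Hermitian}\big\}. \]
\end{theorem}

\begin{proof}
If not, then for some $e$ there is a sequence of split subvarieties $Z_i$ as in Section 5 with $x_i\notin\Sigma_e$. Then $x\notin\Sigma_e$. We shall find a Hermitian subvariety through $x$ that satisfies \eqref{bound}.

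Let $C\subseteq E$ be the field of constants of the $\partial_j$. Let $Y_C$ be the smooth locus of the Zariski closure of $x$ in $S_C$, and put $Y=Y_C\otimes\kappa$. Since $\theta$ is $C$-linear, $\hat x$ factors through $Y$. By the Wronskian criterion, elements of $E$ that are linearly independent over $C$ have Taylor series that are linearly independent over $\kappa$. In other words, $\kappa\otimes_CE\to\kappa[[s]]$ is injective. It follows that $Y$ is irreducible and that $\hat x$ is Zariski dense in $Y$. So Proposition~\ref{limit} applies.

The variety $Y_C$ is defined over a finitely generated extension $C_0\subseteq C$ of $K$, and $x$ is a generic point over $C_0$. Embed $C_0$ in $\C$ over $K$. Extend the embedding to $C_0(x)$ so that $x$ becomes a general point of $Y$ in the sense of Section 4, and then to an isomorphism $\kappa\cong\C$. This is the isomorphism we use.

Suppose that $Y$ is not Hermitian. Then some $\Q$-simple ideal $\g'$ of $\g=\g_Y$ satisfies the hypothesis of Proposition~\ref{rank}, so its period map has rank
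\begin{equation}\label{small}
r'<-\pair{\rho_{\g'}}{\mu}.
\end{equation}
The fiber of this period map through $x$ is smooth of codimension $r'$ at $x$. It is a Hodge locus, so by \cite{CDK} it is the germ of a smooth subvariety $Y'\subseteq Y$. The monodromy of $\g'$ on $Y'$ preserves a polarized integral Hodge structure and is therefore finite. Hence $\g_{Y'}$ is a rational ideal of $\g$ whose complementary ideal $\h$ contains~$\g'$. The period map of $\h$ is constant on $Y'$. Since $x$ is general, its generic rank is at most $r'$.

Choose $R$ so that Lemma~\ref{spread} holds for both $Y$ and $Y'$. Then for almost all $i$ Frobenius preserves $\g_{Y'}$. So $\tau$ preserves $\g_{Y'}$ and $\h$, and $\rho_\h$ is a sum of some of the~$\omega_I$. Take $\mu'$ from Proposition~\ref{limit}, satisfying \eqref{ineq2}. Then $\pair{\rho_\h}{\mu'}\geq0$, and part~(b) gives
\[ r'\geq\pair{\rho_\h}{\mu'-\mu}\geq-\pair{\rho_\h}{\mu}\geq-\pair{\rho_{\g'}}{\mu}. \]
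This contradicts \eqref{small}.

Thus $Y$ is Hermitian. By Proposition~\ref{limit}(a), \eqref{ineq2}, and \eqref{rho},
\[ \dim Y-e\geq\pair{\rho}{\mu'-\mu}\geq-\pair{\rho}{\mu}=\tfrac12\delta(Y). \]
Hence $x\in\Sigma_e$, a contradiction.
\end{proof}

\begin{corollary}\label{finite}
For large $p$, every nonconstant morphism ${\mathbb P}^1_k\to S_k$ has image in~$\Sigma_1$. If $S_\C$ has no Hermitian subvariety $Y$ with $\dim Y\geq1+\delta(Y)/2$, then for large $p$ there are only finitely many supersingular fibers over $k$.
\end{corollary}

\begin{proof}
The normalization of the image of ${\mathbb P}^1_k$ is again ${\mathbb P}^1_k$. An isocrystal on ${\mathbb P}^1_k$ gives a bundle with connection on the projective line in characteristic zero, so it is constant. The image is therefore split. For the second assertion, the hypothesis says that every $\Sigma_e$ is empty.
\end{proof}

{\bf Example 2:} Let $S_\C$ be a surface on which the period map contracts no curve. A Hermitian subvariety of positive dimension has $\delta(Y)\geq1$, so \eqref{bound} forces it to be open in $S_\C$. Thus, unless $S_\C$ is itself Hermitian, the supersingular locus in all of $S_k$ is finite for large $p$. On the other hand, a Hilbert modular surface has $\delta=2$ and contains supersingular curves at every good inert prime (\cite{GO}). So the factor $1/2$ in \eqref{bound} cannot be increased.

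\section{Newton strata}

In this section we take $Y=S_\C$ and assume that $\g=\g_Y$ is simple over $\Q$. Let $r$ be the generic rank of the period map.

The compactifications in the proof of Lemma~\ref{spread} can now be chosen over $K$. Applied at the generic point of $S$, that proof gives a dense open set $U_0\subseteq S$ on which $\g$ is a horizontal direct summand of $\End{\mathcal H}$. It also shows that ${\rm Spec}\,R$ may be taken to be a connected \'etale cover of $U_0$. In particular $\g$ defines an $F$-isocrystal on each $U_{0,k}$. The {\it Newton strata\/} are the loci on which its Newton polygon is constant. At each geometric point, $(\tau,\mu,\nu)$ is well defined up to a diagram automorphism. For a subvariety $Z\subseteq U_{0,k}$, let $c(Z)$ be the value of \eqref{c} at the generic point.

\begin{proposition}\label{lower}
There is a dense open set $U\subseteq U_0$ with the following property. For every $k$ and every subvariety $Z\subseteq U_k$ of codimension less than $r$, some Weyl conjugate $\mu'$ of $\mu$ satisfies \eqref{ineq1} and \eqref{one} at the generic point of $Z$, and
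\[ \codim Z\geq c(Z). \]
\end{proposition}

\begin{proof}
The scheme $U_0$ has countably many open subsets, so there is a decreasing cofinal sequence $U_1\supseteq U_2\supseteq\cdots$ of dense ones. Suppose that each $U_i$ contains a counterexample $Z_i$. We may assume that all have the same dimension $e>\dim S_\C-r$. Then ${\rm char}\,k_i\to\infty$, and the point $x$ of Section 5 lies over the generic point of $S$. Choose $\kappa\cong\C$ so that $x$ is general.

The fiber of the period map through $x$ has dimension less than $e$, so the period map is not constant on the Zariski closure of $\hat x$. The monodromy Lie algebra of this closure is thus a nonzero rational ideal of $\g$, and so equals $\g$. Take $\mu'$ from Proposition~\ref{limit}. Since $\mu'-\mu$ lies in the coroot lattice, each $\pair{\omega_I}{\mu'-\mu}$ is an integer. By \eqref{ineq1}, for almost all $i$ we have
\[ \codim Z_i\geq\sum_I\pair{\omega_I}{\mu'-\mu}\geq\sum_I\big\lceil\pair{\omega_I}{\nu-\mu}\big\rceil=c(Z_i). \]
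So almost all $Z_i$ are not counterexamples.
\end{proof}

The opposite inequality is the usual consequence of purity. We include the argument because $\mu$ is not minuscule here.

\begin{lemma}\label{upper}
Every component $Z$ of a Newton stratum in $U_k$ satisfies $\codim Z\leq c(Z)$.
\end{lemma}

\begin{proof}
On an irreducible variety, the locus where the Newton polygon of an $F$-isocrystal is not generic has pure codimension one (\cite[Theorem~4.1]{dJO}). So there is a chain of irreducible closed sets, from a component of $U_k$ down to $\overline Z$, in which each step lowers the dimension by one and changes the generic Newton polygon. By Mazur's inequality $c\geq0$. It suffices to show that $c$ increases at each step.

Realize a step by a map from ${\rm Spec}\,R_1$, where $R_1$ is the perfection of a power series ring in one variable over an algebraically closed field. The map lifts to a homomorphism $R\to W(R_1)$. Over the domain $W(R_1)[1/p]$ we have $\Phi=b\tau\sigma$, so $\tau$ and $\mu$ are the same at both points. Let $\nu$ and $\nu'\neq\nu$ be the generic and special Newton points. Apply Grothendieck's specialization theorem (\cite[2.3.1]{Ka}) to the Weyl modules used in Proposition~\ref{position}. It gives $\pair{\omega_I}{\nu'-\nu}\geq0$ for all $I$. Thus $\nu'-\nu$ is a nonnegative combination of simple coroots, and $c$ does not decrease.

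If the roots in $I$ are not orthogonal to $\nu$, then $\pair{\omega_I}{\nu-\mu}\in\Z$. This is the integrality of break points (\cite{Ko}, \cite{Ch}). So if $c$ is unchanged, $\nu'-\nu$ involves only simple coroots orthogonal to $\nu$. Then $(\nu,\nu'-\nu)=0$ for an invariant inner product, while $(\nu',\nu'-\nu)\leq0$ because $\nu'$ is antidominant. Subtracting gives $\nu'=\nu$, a contradiction.
\end{proof}

Proposition~\ref{lower} and Lemma~\ref{upper} together give our second result.

\begin{theorem}\label{strata}
Suppose that the monodromy Lie algebra of $S_\C$ is simple over $\Q$, and let $r$ be the generic rank of the period map. There is a dense open set $U\subseteq S$ such that, for every $k$ and every component $Z$ of a Newton stratum in $U_k$, one has $\codim Z=c(Z)$ if $c(Z)\leq r$, and $\codim Z\geq r$ if $c(Z)>r$.
\end{theorem}

{\bf Example 1 (cont.):} In the symplectic case the strata of $\g$ and of ${\mathcal E}$ have the same components, since under specialization either polygon is unchanged exactly when $\nu$ is. So every component in $U_k$ of codimension less than $r$ has codimension given by the lattice point count \eqref{csp}.

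Moreover, {\it its Newton polygon meets every edge of the Hodge polygon}. Indeed, \eqref{one} says that $m_a\leq m_b+1$ for $a<b$. Given a Hodge slope $t$, all entries less than $t$ therefore precede all entries greater than $t$. Let $j$ be the index of the last entry less than $t$, or $0$ if there is none. Then $(j,{\rm HP}(j))$ lies on the edge of slope $t$, and
\[ {\rm HP}(j)=m_1+\dots+m_j\geq{\rm NP}(j)\geq{\rm HP}(j). \]

This applies to $A$-hypergeometric families. Let $A$ be the set of lattice points of a smooth polytope of dimension $w+1$, with $w$ odd, and let $X_\lambda$ be the hypersurface $\sum_{{\bf a}\in A}\lambda_{\bf a}x^{\bf a}=0$ in the associated toric variety. The toric variety has no odd cohomology, so the monodromy on $H^w(X_\lambda)$ is Zariski dense in the symplectic group (\cite[5.10]{De2}). Whenever this cohomology is nonzero, both conclusions hold.

{\bf Example 3:} Let $S$ be the space of nonsingular forms of degree $d\geq n+2$ in $n+2$ variables, with $w=n\geq2$ and $(n,d)\neq(2,4)$. Then $\g$ is the symplectic or orthogonal algebra of the primitive cohomology (\cite{Be}), and it is not Hermitian. By the infinitesimal Torelli theorem (\cite{Gr}),
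\[ r=\binom{n+1+d}{d}-(n+2)^2. \]
This is the codimension of the ${\rm GL}_{n+2}$-orbits, so a component of a stratum of codimension at least $r$ consists of a single isomorphism class. If $\nu=0$, then $c\geq-\pair{\rho}{\mu}>r$ by Proposition~\ref{rank}. Thus each $U_k$ contains only finitely many supersingular hypersurfaces up to isomorphism.

For odd $n$ much more is true. Since $h^{0,n}>0$, a Newton polygon meeting the Hodge edge of slope $1$ has a slope less than $1$. So $U_k$ contains only finitely many hypersurfaces with all slopes at least $1$. By \cite{Ax}, these are the hypersurfaces that satisfy $\#X({\mathbb F}_{q^m})\equiv1\pmod{q^m}$ for all $m$, over a field of definition ${\mathbb F}_q$. For $d\leq n+1$ this congruence holds for every hypersurface.

For quintic threefolds we have $r=101$ and Hodge numbers $1,101,101,1$. Replace $m$ slopes $1$ and $m$ slopes $2$ of the Hodge polygon by $2m$ slopes $3/2$. Then \eqref{csp} gives $c=\lfloor(m+1)^2/4\rfloor$. For $m\leq19$, every component of this stratum in $U_k$ has exactly that codimension. A polygon in which $3/2$ has multiplicity at least $40$ has $c\geq110$, and so occurs for only finitely many quintics in $U_k$ up to isomorphism.

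\end{document}
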